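# Edgeworth expansion of the entire spectrum of non-Gaussian sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For data with smooth i.i.d. entries, we expand the joint law of all eigenvalues of a high-dimensional sample covariance matrix around the corresponding law for Gaussian data. The expansion holds in total variation and to every order, and it assumes no moment matching. Its leading term is an explicit likelihood ratio, and each correction is a polynomial in finitely many spectral moments. One expansion covers all spiked covariances $\Sigma_0\oplus I$: below, at and above the phase transition. In the null case we deduce the first two non-Gaussian corrections to the Tracy–Widom law. After a kurtosis shift the convergence rate is $O(n^{-2/3})$; the best previous rate for non-Gaussian data was $n^{-1/3+\varepsilon}$.

## 1. Introduction

### 1.1 Previous results

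For a supercritical spiked eigenvalue, Yang and Johnstone [YJ] proved a first-order Edgeworth expansion for Gaussian data. Wei, Hu and Bai [WHB] extended it to non-Gaussian data, with error $o(n^{-1/2})$. They leave higher orders open and identify the missing expansion for linear spectral statistics as the obstacle.

For the largest eigenvalue in the null case, Ma [Ma] proved the Tracy–Widom rate $n^{-2/3}$ for Gaussian data. For non-Gaussian data, Wang [W] obtained $n^{-2/9+\varepsilon}$. Schnelli and Xu [SX] obtained $n^{-1/3+\varepsilon}$ and suspected that this is optimal. Higher soft-edge corrections are known for invariant ensembles [Bo, LMZ]. Kurtosis corrections are known for the edge location of sparse matrices [HLS] and at the hard edge of complex Gaussian-divisible matrices [EGP].

Comparison theorems such as [TV] concern smooth functions of a few eigenvalues. Closest in spirit to our work, Chen and Li [CL] deduce total variation convergence of spectral laws from a low-degree hypothesis, after adding Ornstein–Uhlenbeck noise for a fixed time. Here no noise is added, the two laws generally stay apart, and we expand their likelihood ratio to all orders.

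### 1.2 Setting

Call a law $\mu$ with mean $0$ and variance $1$ **admissible** if it is the law of $\psi(g)$, where $g$ is standard normal, $\psi$ is smooth, $\psi'>0$, and
$$|\psi^{(k)}(g)|+1/\psi'(g)\le C_{k,\varepsilon}\,e^{\varepsilon g^2}\qquad\text{for all }k\ge0,\ \varepsilon>0 .$$
After standardization, examples include lognormal laws, logistic laws and finite Gaussian mixtures. Let $\boldsymbol\kappa=(\kappa_3,\kappa_4,\dots)$ be the cumulants of $\mu$, and put $\kappa=\kappa_4>-2$.

Fix $r\ge0$. Let $X$ be an $(r+p)\times n$ matrix with i.i.d. admissible entries, and let $G$ be its standard Gaussian counterpart. We assume
$$\gamma:=p/n\longrightarrow\gamma_\infty\in(0,\infty)\setminus\{1\}.$$
Write $x_1,\dots,x_r\in\mathbb R^n$ for the first $r$ rows and $B$ for the remaining $p\times n$ block. Put $S=B^TB/n$, with nonzero eigenvalues $\lambda_1\ge\dots\ge\lambda_N$, where $N=\min(p,n)$.

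A set or function is **invariant** if it is preserved by all maps $(x_a,B)\mapsto(Ox_a,O'BO^T)$ with $O\in O(n)$ and $O'\in O(p)$. Let $\Sigma=\Sigma_0\oplus I_p$, where $\Sigma_0$ is any positive definite $r\times r$ matrix. Then all eigenvalues of the spiked sample covariance matrix $\Sigma^{1/2}XX^T\Sigma^{1/2}/n$ are invariant. So are, up to sign, the first $r$ coordinates of the eigenvector of each simple eigenvalue.

Let $\lambda_\pm=(1\pm\sqrt\gamma)^2$, and let
$$\nu_\gamma=(1-\gamma)_+\delta_0+\frac{\sqrt{[(\lambda_+-\lambda)(\lambda-\lambda_-)]_+}}{2\pi\lambda}\,d\lambda$$
be the Marchenko–Pastur law of $S$. With $z=(\lambda-1-\gamma)/(2\sqrt\gamma)$ and Chebyshev polynomials $T_j,U_j$ (where $U_{-1}=0$), set
$$q_j(\lambda)=\sqrt{2/j}\;T_j(z),\qquad \pi_j(\lambda)=U_{j-1}(z)+\gamma^{-1/2}U_{j-2}(z)\qquad(j\ge1).$$
The $\pi_j$ are the orthonormal polynomials of $\nu_\gamma$. The **statistics of level $j$** are
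$$Y_j=\operatorname{Tr}q_j(S)-\mathbb E\operatorname{Tr}q_j(S(G)),\qquad V_{ab,j}=\frac{x_a^T\pi_j(S)x_b-\delta_{ab}\operatorname{Tr}\pi_j(S)}{\sqrt{n(1+\delta_{ab})}}\quad(1\le a\le b\le r).$$
In particular,
$$Y_1=\frac{\operatorname{Tr}S-p}{\sqrt{2\gamma}},\qquad Y_2=\frac{\operatorname{Tr}S^2-2(1+\gamma)\operatorname{Tr}S+p(1+\gamma)-\gamma}{2\gamma}.$$
Finally, define
$$\rho=\exp\Big(\frac\kappa2Y_2-\frac{\kappa^2}8\Big)\prod_{y\in\{Y_1,V_{11,1},\dots,V_{rr,1}\}}\frac1{\sqrt{1+\kappa/2}}\exp\Big(\frac{\kappa y^2}{2(2+\kappa)}\Big).$$

### 1.3 New results

**Theorem 1.** There are polynomials $P_0=1,P_1,P_2,\dots$, each in finitely many of the statistics, with the following property. Fix $K\ge1$, and let $\ell\ge2$ bound the levels occurring in $P_1,\dots,P_{K-1}$. Let $\Omega_L$ be the event that all statistics of level at most $\ell$ have absolute value at most $L\sqrt{\log n}$. For every sufficiently large constant $L$,
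$$\sup_{A\ \mathrm{invariant}}\Big|\,\mathbb P(X\in A)-\mathbb E\Big[\Big(\mathbf 1_A\mathbf 1_{\Omega_L}\,\rho\sum_{j<K}n^{-j/2}P_j\Big)(G)\Big]\Big|=O(n^{-K/2}).$$
The coefficients of $P_j$ are polynomials in $\gamma^{\pm1/2}$, $(2+\kappa)^{-1}$ and finitely many cumulants. If $r=0$, then $P_j=0$ for odd $j$.

In the null case, therefore, the whole spectrum has likelihood ratio $\rho$ with respect to the Wishart spectrum, up to $O(1/n)$. To that accuracy, non-Gaussianity is visible only through $\operatorname{Tr}S$ and $\operatorname{Tr}S^2$. If also $\kappa=0$, the two spectra are $O(1/n)$ apart in total variation, whatever the skewness.

For spiked models the estimate is uniform in $\Sigma_0$. The spikes may depend on $n$, be critical, or coincide.

For the second theorem take $r=0$. Put $n'=n-\frac12$, $p'=p-\frac12$, and
$$m_n=(\sqrt{n'}+\sqrt{p'})^2,\quad \sigma_n=\sqrt{m_n}\,(n'^{-1/2}+p'^{-1/2})^{1/3},\quad h=(n^{-1/2}+p^{-1/2})^{2/3}.$$
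Let $F_n(s)=\mathbb P(n\lambda_1\le m_n+\sigma_ns)$, and let $F_n^G$ be the same function for Gaussian data. Let $F$ be the real Tracy–Widom distribution function.

**Theorem 2.** For every $s_0\in\mathbb R$ and $\varepsilon>0$, uniformly in $s\ge s_0$,
$$F_n(s)=F_n^G(s)-\kappa hF'(s)+\tfrac12\kappa(\kappa+1)h^2F''(s)+O(n^{-1+\varepsilon}).$$
Consequently
$$\sup_{s\ge s_0}|F_n(s+\kappa h)-F(s)|=O(n^{-2/3}).$$
If $\kappa\neq0$, the uncorrected error $\sup_{s\ge s_0}|F_n-F|$ has exact order $n^{-1/3}$.

**Scope.** Theorem 1 needs some smoothness, since for discrete entries the two laws are mutually singular. Admissibility is stronger than the hypotheses of [WHB] and [SX]; for example, it excludes uniform and Gamma laws. Unlike [WHB], we confine the spike directions to a fixed number of coordinates. Theorem 1 expands around the finite-$n$ law for Gaussian data, and we do not re-expand its terms around the normal limit of a supercritical spike.

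### 1.4 Method

Section 3 shows that the statistics of level at most $n^{\varepsilon}$ are sufficient, up to an error smaller than any power of $n$. It combines rigidity with the reverse heat flow of [EPRSY] and Wang's Harnack inequality [Wa]. The principle that mesoscopic statistics control local ones goes back to [BEYY].

Sections 4–6 expand the law of these statistics in growing dimension. They use iterated covariance identities [NP, Ba] and a version of the polynomial method of [CGTV]. Section 7 proves Theorem 2.

## 2. Conventions and cited results

Fix a sufficiently small $\delta>0$ and put
$$u=n^{-1/2},\qquad M=\lceil n^{6\delta}\rceil .$$
We write $\xi=\tilde O(a)$ if $\|\xi\|_{L^q}\le C_qn^{C\delta}a$ for all $q$. The exponent $C$ may depend on fixed orders of derivatives and expansions, but not on $\delta$ or $q$. Uniform bounds of this kind are preserved by maxima of polynomially many terms and by sums of $M^{O(1)}$ terms.

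A quantity is **negligible** if it is $O(n^{-D})$ for every $D$. An event is negligible if its probability is. Let $\mathbf Y=(\mathbf Y_\alpha)$ be the vector of the $O(M)$ statistics of level at most $M$.

We use the following published results.

**(R) Rigidity** [BEKYY, Theorem 2.10]. Define $\bar\lambda_k\in[\lambda_-,\lambda_+]$ by $\nu_\gamma([\bar\lambda_k,\infty))=k/n$. For each $\varepsilon>0$, outside a negligible event,
$$|\lambda_k-\bar\lambda_k|\le n^{-2/3+\varepsilon}\min(k,N+1-k)^{-1/3}\qquad(1\le k\le N).$$
This is uniform over standardized entry laws with given bounds on all moments.

**(Q) Quadratic forms** [BS2, Lemma B.26]. For deterministic $A$,
$$\|x_a^TAx_b-\delta_{ab}\operatorname{Tr}A\|_{L^q}\le C_q\|A\|_{HS}.$$

**(C) Central limit theorem** ([BS1]; [WY, Theorem A.1] for general $\kappa$). Any fixed number of the $Y_j$ converge jointly to independent normal variables. The limits are $N(0,1+\kappa/2)$ for $j=1$, $N(\kappa/2,1)$ for $j=2$, and $N(0,1)$ for $j\ge3$.

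**(D) Diagonal entries** (a consequence of [BEKYY, Theorem 2.4]). For a fixed polynomial $f$, we have $f(S)_{11}-\int f\,d\nu_\gamma\to0$ in $L^2$.

**(G) Gaussian rate** [Ma, Theorem 1]. $\sup_{s\ge s_0}|F_n^G(s)-F(s)|=O(n^{-2/3})$.

**(I) Invariant polynomials** [Pr]. By the first fundamental theorem for orthogonal groups, the invariant polynomials are generated by the $\operatorname{Tr}S^j$ and $x_a^TS^{j-1}x_b$. These generators have degree $2j$. Hence an invariant polynomial of degree at most $w$ is a linear combination of monomials in the statistics, of total level at most $w/2$.

We also use Gaussian concentration, the Gaussian Poincaré inequality, and Meyer's inequality [Nu, §1.5]. The last says that $\operatorname{div}^*v=g\cdot v-\operatorname{div}v$ is bounded from the Gaussian Sobolev space $\mathbb D^{k+1,q}$ to $\mathbb D^{k,q}$ for $1<q<\infty$. Derivatives are measured in Hilbert–Schmidt norm, and the constants do not depend on the dimension.

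## 3. The low-level statistics are sufficient

**Lemma 3.1.** Let $t=n^{-\delta}$ and fix $D$. There is a matrix $Z$ with i.i.d. standardized entries, each of whose moments is bounded uniformly in $n$, such that $X$ is within $O(n^{-D})$ in total variation of $e^{-2t}Z+\sqrt{1-e^{-4t}}\,G$. Here $Z$ and $G$ are independent.

*Proof.* The density $f$ of $\mu$ satisfies $f(\psi(g))=(2\pi)^{-1/2}e^{-g^2/2}/\psi'(g)$. Thus $(f^{(k)}/f)(\psi(g))$ is a polynomial in $g$, $1/\psi'$ and derivatives of $\psi$. It follows that $f$, extended by zero, is smooth, and that $f^{(k)}/f$ has all moments under $\mu$.

Put $\tau=1-e^{-4t}$, let $\varphi^\tau$ be the $N(0,\tau)$ density, and for $J\ge2$ set
$$f_\tau=\sum_{j<J}\frac{(-\tau/2)^j}{j!}f^{(2j)} .$$
The $\tau$-derivative of $f_\tau*\varphi^\tau$ telescopes, which gives $\|f_\tau*\varphi^\tau-f\|_1=O(\tau^J)$.

The function $f_\tau$ has mass $1$, mean $0$ and second moment $1-\tau$. It equals $f(1+\tau R)$, where $R$ is bounded in every $L^q(\mu)$. By Markov's inequality, its negative part has negligible mass and negligible moments.

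Take the entries of $Z$ from the normalized and standardized positive part. After convolution with $\varphi^\tau$, these adjustments cost a negligible amount in total variation. Summing over entries gives $O(n^2\tau^J)$. Choose $J$ large. ∎

The group acts by Euclidean isometries. Let $d(X,X')$ be the Hilbert–Schmidt distance between the orbits of $X$ and $X'$.

**Lemma 3.2.** There is an invariant set $\mathcal R$ of $d$-diameter at most $n^{2\delta}$ such that $\mathbb P(Z\notin\mathcal R)$ and $\mathbb P(G\notin\mathcal R)$ are negligible.

*Proof.* Put $\bar s_k=(n\bar\lambda_k)^{1/2}$. The square-root behaviour of $\nu_\gamma$ at its edges gives
$$\sum_k(\bar s_k-\bar s_{k+1})^2\le Cn^{-1/3}\sum_{k\le N}k^{-2/3}\le C.\tag{3.1}$$
By the same sum and (R), the vector $s$ of singular values of $B$ satisfies $|s-\bar s|\le n^\delta$ outside a negligible event. This proves the lemma when $r=0$.

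For $r\ge1$, form a tree of blocks of indices. The root is $\{1,\dots,n\}$. If $N<n$, split it into $\{1,\dots,N\}$ and the kernel block $\{N+1,\dots,n\}$. Bisect $\{1,\dots,N\}$ repeatedly until the blocks have size of order $n^{3\delta}$.

Let $\Xi$ be the $n\times r$ matrix of coordinates of $x_1,\dots,x_r$ in a right singular basis of $B$. Let $\Xi_I$ consist of its rows in $I$. Define $\mathcal R$ by requiring that $|s-\bar s|\le n^\delta$ and that, for some such basis,
$$\|\Xi_I^T\Xi_I-|I|\,\mathrm{Id}\|\le n^\delta|I|^{1/2}\quad\text{for every block }I.\tag{3.2}$$
Since the $x_a$ are independent of $B$, (Q) gives the probability bounds.

Take two points of $\mathcal R$. At cost $2n^\delta$ we may assume that they are $(\Xi,\bar B)$ and $(\Xi',\bar B)$, where $\bar B$ is rectangular diagonal with entries $\bar s$.

We first bound the cost of rotating $\Xi$. Suppose that $O=\bigoplus O_I$ acts inside disjoint blocks $I\subset\{1,\dots,N\}$. Rotating $\bar B$ by $O$ on both sides, and using Cauchy–Schwarz and (3.1), we get
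$$d\big((\Xi,\bar B),(O\Xi,\bar B)\big)^2\le\sum_I\|O_I-\mathrm{Id}\|_{HS}^2\max_{k,l\in I}(\bar s_k-\bar s_l)^2\le C\max_I|I|\,\|O_I-\mathrm{Id}\|_{HS}^2 .\tag{3.3}$$
A rotation of the kernel block costs nothing. For a rotation of the root, the final bound in (3.3) holds because $\|\bar B\|\le C\sqrt n$.

Any orthonormal $r$-frame $E$ can be mapped to another one, $E'$, by an orthogonal $O$ with $\|O-\mathrm{Id}\|_{HS}\le C_r\|E-E'\|$. Indeed, one can align the columns successively by plane rotations.

We align the frames $E_I=\Xi_I(\Xi_I^T\Xi_I)^{-1/2}$ with the frames $E'_I$, one generation at a time, starting from the leaves. A rotation inside $I$ preserves the Gram matrices of $I$ and of its ancestors.

- At the leaves, (3.3) bounds the cost by $Cn^{3\delta/2}$.
- If the frames of the children of $I$ agree, then (3.2) gives $\|E_I-E_I'\|\le Cn^\delta|I|^{-1/2}$. So each later generation costs at most $Cn^\delta$.
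- When the root frames agree, (3.2) gives $\|\Xi-\Xi'\|_{HS}\le Cn^\delta$.

There are $O(\log n)$ generations, so the total cost is at most $n^{2\delta}$ for large $n$. ∎

**Proposition 3.3.** For each $D$ there is a polynomial $\Pi_n$ such that, uniformly over invariant measurable $f$ with $|f|\le1$,
$$\mathbb Ef(X)=\mathbb E\big[f(G)\,\Pi_n(\mathbf Y(G))\big]+O(n^{-D}).$$

*Proof.* Let $Q_tf(x)=\mathbb Ef(e^{-t}x+\sqrt{1-e^{-2t}}\,G)$ be the Ornstein–Uhlenbeck semigroup. A Gaussian shift and Cauchy–Schwarz give the Harnack inequality
$$|Q_tf(x)|^2\le Q_t(f^2)(x')\exp\frac{|x-x'|^2}{e^{2t}-1}.$$
If $f$ is invariant, so is $Q_t(f^2)$, and we may replace $|x-x'|$ by $d(x,x')$. Average over Gaussian $x'\in\mathcal R$. With $t=n^{-\delta}$, Lemma 3.2 yields
$$\sup_{x\in\mathcal R}|Q_tf(x)|\le\sqrt2\,e^{n^{5\delta}/4}\,\|f(G)\|_{L^2}.$$
Therefore the functional $f\mapsto\mathbb E[\mathbf 1_{\mathcal R}(Z)Q_tf(Z)]$ on invariant Gaussian $L^2$ functions is represented by an invariant function $\zeta$ of norm at most $\sqrt2e^{n^{5\delta}/4}$.

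By Lemma 3.1, for invariant $f$ with $|f|\le1$,
$$\mathbb Ef(X)=\mathbb E[\mathbf 1_{\mathcal R}(Z)Q_{2t}f(Z)]+O(n^{-D})=\langle f,Q_t\zeta\rangle+O(n^{-D}).$$
The part of $Q_t\zeta$ of Hermite degree above $2M$ has norm at most $\sqrt2\exp(n^{5\delta}/4-2tM)$. This is negligible because $tM\ge n^{5\delta}$. The remaining part is an invariant polynomial of degree at most $2M$. Apply (I). ∎

## 4. Integration by parts for the low-level statistics

Let $\chi$ be a smooth cutoff that equals $1$ within distance $M^{-2}$ of $[\lambda_-,\lambda_+]$ and vanishes beyond distance $2M^{-2}$. In the definition of $\mathbf Y$, replace $q_j$ by $\chi q_j$ and $\pi_j$ by $\chi\pi_j$.

If $\gamma<1$, make two further changes to account for the zero eigenvalues. Add the constant $(n-p)q_j(0)$ to the modified $Y_j$. Add to $\chi\pi_j$ a fixed narrow bump at zero of height $\pi_j(0)$. Orthonormality gives $\pi_j(0)^2\le(1-\gamma)^{-1}$.

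Call the resulting vector $W$. By (R), $W=\mathbf Y$ outside a negligible event. On the support of $\chi$ we have $|q_j|+|\pi_j|\le CM$ for $j\le M$. Markov's inequality for polynomials then shows that every fixed derivative of the new test functions is $\tilde O(1)$.

For a multilinear form, $\|\cdot\|_{op}$ denotes its supremum over Euclidean unit vectors.

**Lemma 4.1.** As functions of $X$, for each $j\ge1$,
$$\|D^jW_\alpha\|_{op}=\tilde O(n^{-(j-1)/2}),\qquad\|D^jW_\alpha\|_{HS}=\tilde O(1),\qquad\|\nabla W_\alpha\|_\infty=\tilde O(n^{-1/2}).\tag{4.1}$$
Outside a negligible event, the matrix $(\langle\nabla W_\alpha,\nabla W_\beta\rangle)$ is at least $n^{-C\delta}\mathrm{Id}$.

*Proof.* Put $\hat B=\begin{pmatrix}0&B\\B^T&0\end{pmatrix}$. For one of our test functions $f$, the matrix $f(S)$ is a block of $f(\hat B^2/n)$. Fourier inversion writes the latter as a mixture of the matrices $e^{i\omega\hat B/\sqrt n}$, with a weight whose absolute moments are $\tilde O(1)$. By Duhamel's formula, its derivative in directions $v_1,\dots,v_j$ is a mixture, of total weight $\tilde O(n^{-j/2})$, of products
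$$E_0\hat v_{\sigma(1)}E_1\cdots\hat v_{\sigma(j)}E_j,$$
where the $E_i$ are unitary and $\sigma$ is a permutation.

The trace of a block of such a product is a multilinear form with operator norm $O(\sqrt n)$ and Hilbert–Schmidt norm $O(n^{j/2})$. Its pairing with $x_a$ and $x_b$ has norms $O(|x_a||x_b|)$ and $O(|x_a||x_b|n^{(j-1)/2})$, respectively. Differentiating in $x_a$ replaces $|x_a|=\tilde O(\sqrt n)$ by $1$ in the first norm and by $O(\sqrt n)$ in the second. This proves the first two bounds.

The derivative of $f(S)$ in a single entry of $B$ has trace norm $\tilde O(n^{-1/2})$. Also $(f(S)x_b)_i=\tilde O(1)$, by independence of $x_b$ and $B$. Together with (Q), these facts prove the third bound.

For the last claim we work on the rigidity event. Up to errors of size $n^{-1+C\delta}$,
$$\langle\nabla Y_j,\nabla Y_k\rangle=\frac4n\operatorname{Tr}\big(Sq_j'(S)q_k'(S)\big)\approx4\int\lambda q_j'q_k'\,d\nu_\gamma=2j\,\delta_{jk}.$$
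Next consider the gradients of the $V_{ab,j}$ with respect to $x_1,\dots,x_r$ only. By (Q), (R) and orthonormality, their Gram matrix is $2\,\mathrm{Id}+O(n^{-1/2+C\delta})$ outside a negligible event.

The $Y_j$ do not depend on the $x_a$. Hence, for $\theta=(\theta_Y,\theta_V)$,
$$|\nabla(\theta\cdot W)|\ge\max\big(|\theta_V|,\ |\theta_Y|-n^{C\delta}|\theta_V|\big)\ge n^{-C'\delta}|\theta|.\qquad∎$$

For the rest of this section write $X=\psi(g)$ entrywise, and differentiate with respect to the Gaussian array $g$. The maxima over entries of $|\psi^{(k)}(g_e)|$ and $1/\psi'(g_e)$ are $\tilde O(1)$. So the Hilbert–Schmidt bounds and the Gram matrix bound of Lemma 4.1 remain true in these coordinates.

For a tuple $\boldsymbol\beta=(\beta_1,\dots,\beta_m)$, put $|\boldsymbol\beta|=m$, $\partial_{\boldsymbol\beta}=\partial_{\beta_1}\cdots\partial_{\beta_m}$ and $W_{\boldsymbol\beta}=(W_{\beta_1},\dots,W_{\beta_m})$. The norm $\|\Psi\|_{C^k}$ is the largest supremum of a partial derivative of order at most $k$.

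**Lemma 4.2.** For $m\ge2$, the joint cumulants of $W$ of order $m$ are $\tilde O(n^{-(m-2)/4})$. For every $J$,
$$\mathbb E[W_\alpha\Psi(W)]=\sum_{|\boldsymbol\beta|\le J}\frac{\operatorname{cum}(W_\alpha,W_{\boldsymbol\beta})}{|\boldsymbol\beta|!}\,\mathbb E\,\partial_{\boldsymbol\beta}\Psi(W)+\tilde O(n^{-J/4})\|\Psi\|_{C^J}.\tag{4.2}$$

*Proof.* Put $\|v\|_*=\max(\|v\|_\infty,n^{-1/4}|v|)$. Let $\partial_{\mathbf v}$ denote a fixed number of derivatives, possibly zero, in directions satisfying $\|v_i\|_*\le1$. We claim that
$$\sup_{\mathbf v}\Big(\|\nabla\partial_{\mathbf v}W_\alpha\|_*+\|\nabla^2\partial_{\mathbf v}W_\alpha\|_{op}\Big)=\tilde O(n^{-1/4}).\tag{4.3}$$
In the $X$ coordinates this is immediate from (4.1).

To pass to $g$, use the chain rule. It replaces directions by entrywise products of directions and derivatives of $\psi$, and such products satisfy $\|v\circ w\|_*\le\|v\|_\infty\|w\|_*$. The chain rule also adds diagonal terms to the Hessian, which are controlled by the $\ell^\infty$ part of the gradient bound. This proves (4.3).

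For a smooth function $H$ of $g$, define
$$\mathcal UH=\int_0^\infty e^{-t}Q_t\nabla H\,dt,\qquad\Gamma_\beta H=\langle\nabla W_\beta,\mathcal UH\rangle .$$
The Gaussian covariance identity reads
$$\mathbb E[(H-\mathbb EH)\Psi(W)]=\sum_\beta\mathbb E[\Gamma_\beta H\;\partial_\beta\Psi(W)].\tag{4.4}$$

Say that $H$ has order $\theta$ if $\sup_{\mathbf v}|\nabla\partial_{\mathbf v}H|=\tilde O(n^{-\theta})$ for every fixed number of directions. By Jensen's inequality, $\sup_{\mathbf v}|\partial_{\mathbf v}\mathcal UH|$ then obeys the same bound. By (4.3), $W_\alpha$ has order $0$.

If $H$ has order $\theta$, then $\Gamma_\beta H=\tilde O(n^{-\theta})$. Moreover $\Gamma_\beta H$ has order $\theta+\frac14$. To see this, note that the Jacobian of $\mathcal UH$ is symmetric. So Leibniz's rule writes $\nabla\partial_{\mathbf v}\Gamma_\beta H$ as a sum of terms
$$(\nabla^2\partial_{\mathbf v'}W_\beta)\,\partial_{\mathbf v''}\mathcal UH\qquad\text{and}\qquad\partial_w\partial_{\mathbf v''}\mathcal UH\ \text{ evaluated at }w=\nabla\partial_{\mathbf v'}W_\beta .$$
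Both gain a factor $n^{-1/4}$ by (4.3).

Thus $H_{\boldsymbol\beta}=\Gamma_{\beta_m}\cdots\Gamma_{\beta_1}W_\alpha$ has order $m/4$, and for $m\ge1$ its mean is $\tilde O(n^{-(m-1)/4})$. Iterating (4.4) gives
$$\mathbb E[W_\alpha\Psi(W)]=\sum_{|\boldsymbol\beta|\le J}\mathbb EH_{\boldsymbol\beta}\;\mathbb E\partial_{\boldsymbol\beta}\Psi(W)+\sum_{|\boldsymbol\beta|=J}\operatorname{Cov}\big(H_{\boldsymbol\beta},\partial_{\boldsymbol\beta}\Psi(W)\big).$$
The Poincaré inequality bounds the last sum as required.

Finally, take $\Psi(y)=e^{i\xi\cdot y}$ and expand at $\xi=0$ with $n$ fixed. This identifies the symmetrization of $\mathbb EH_{\boldsymbol\beta}$ with $\operatorname{cum}(W_\alpha,W_{\boldsymbol\beta})/|\boldsymbol\beta|!$. ∎

**Lemma 4.3.** There is a random variable $\vartheta\in[0,1]$, equal to $1$ outside a negligible event, such that for each fixed $|\boldsymbol\beta|$,
$$\mathbb E[\vartheta\,\partial_{\boldsymbol\beta}\Psi(W)]=\tilde O(1)\|\Psi\|_\infty .$$

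*Proof.* Let $\sigma=(\langle\nabla W_\alpha,\nabla W_\beta\rangle)$. By Lemma 4.1, $\operatorname{Tr}\sigma^{-1}\le n^{C\delta}$ outside a negligible event. Let $\vartheta$ be a smooth cutoff of $n^{-C\delta}\operatorname{Tr}\sigma^{-1}$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty]$.

For smooth $H$ supported in $\operatorname{supp}\vartheta$, Gaussian integration by parts gives
$$\mathbb E[H\,\partial_\alpha\Psi(W)]=\mathbb E\Big[\Psi(W)\operatorname{div}^*\Big(H\sum_\beta(\sigma^{-1})_{\alpha\beta}\nabla W_\beta\Big)\Big].$$
The new weight is again supported in $\operatorname{supp}\vartheta$. On that set, every fixed derivative of $\vartheta$, $\sigma^{-1}$ and $\nabla W_\beta$ has Hilbert–Schmidt norm $\tilde O(1)$. Iterate from $H=\vartheta$ and apply Meyer's inequality. ∎

## 5. Expansion of the cumulants

Let $\varphi_\kappa$ be the density of independent normal variables indexed like $\mathbf Y$. They are standard, except that $Y_2$ has mean $\kappa/2$, and $Y_1$ and the $V_{aa,1}$ have variance $1+\kappa/2$. Thus $\rho=\varphi_\kappa/\varphi_0$. Give $\kappa_k$ the **weight** $k$.

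**Lemma 5.1.** For every standardized entry law with all moments, each joint cumulant of the statistics is a polynomial in $u$:
$$\operatorname{cum}(\mathbf Y_{\boldsymbol\alpha})=\sum_{j\ge0}u^jc_{\boldsymbol\alpha,j}(\gamma,\boldsymbol\kappa).$$
The coefficients are polynomials in $\gamma^{\pm1/2}$ and $\boldsymbol\kappa$, and they have these properties.

1. $c_{\boldsymbol\alpha,j}=0$ if $|\boldsymbol\alpha|>2j+2$.
2. For $j\ge1$, $c_{\boldsymbol\alpha,j}$ has weight at most $21j$.
3. The $c_{\boldsymbol\alpha,0}$ are the cumulants of $\varphi_\kappa$.
4. If $r=0$, only even $j$ occur.

*Proof.* Up to constants, the statistics are combinations of $\operatorname{Tr}S^j$, $u\operatorname{Tr}S^j$ and $u\,x_a^TS^{j-1}x_b$. Each of these is a sum of products of entries over walks of length $2j$, multiplied by $n^{-j}$, $n^{-j-1/2}$ or $n^{-j+1/2}$.

Consider $m$ such factors, with $2k$ steps in total. By the formula for cumulants of products, their joint cumulant is a sum over partitions $\mathcal P$ of the steps that connect the $m$ walks. A partition contributes $\prod_{b\in\mathcal P}\kappa_{|b|}$, where $\kappa_1=0$ and $\kappa_2=1$, times the number of labelings in which the steps of each block use the same entry.

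That number is exactly $p^{v_1}n^{v_2}$, where $v_1$ and $v_2$ count the free row and column vertices of the quotient graph. This graph is connected and has $|\mathcal P|$ edges, so $v_1+v_2\le|\mathcal P|+1$.

Put $s=\sum_b(|b|-2)=2k-2|\mathcal P|$. We have shown that the cumulant is a Laurent polynomial in $u$, and that a contribution to $u^j$ satisfies
$$s\le j+m+2,\qquad\text{weight}\le3s.\tag{5.1}$$
Property 4 also follows.

For $m=1$, we have $\mathbb EV_{ab,j}=0$. In $\mathbb E\operatorname{Tr}S^j$, a negative power of $u$ requires $s=0$. Such terms do not depend on the entry law and cancel in $Y_j$.

For $m\ge2$, fix $\boldsymbol\alpha$, an admissible law and a rational $\gamma\ne1$. The cumulants of $\mathbf Y_{\boldsymbol\alpha}$ and $W_{\boldsymbol\alpha}$ differ negligibly. Since $\delta$ is arbitrarily small, Lemma 4.2 forces $c_{\boldsymbol\alpha,j}=0$ for $j<(m-2)/2$.

This is an identity of polynomials, because the vectors $(\kappa_3,\dots,\kappa_k)$ of finite Gaussian mixtures are dense in a set with nonempty interior. So there are no negative powers, and property 1 holds. Property 2 follows from (5.1), since $s\le3j+4\le7j$.

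For property 3 only means and covariances remain. All moments of the statistics are now bounded in $n$, so (C) gives those of the $Y_j$. Since $\mathbb E[V_{ab,j}\mid B]=0$, the $V$'s are uncorrelated with the $Y$'s. Different pairs $(a,b)$ are uncorrelated, and
$$\operatorname{Cov}(V_{ab,j},V_{ab,k}\mid B)=\frac1n\operatorname{Tr}(\pi_j\pi_k)(S)+\delta_{ab}\frac\kappa{2n}\sum_i\pi_j(S)_{ii}\,\pi_k(S)_{ii}.$$
Apply (D), and then the same density argument. ∎

We need this expansion uniformly up to level $M$. If $\mu$ is Gaussian, put $\tilde\mu=\mu$. Otherwise, admissibility lets us choose $T_n$ with $T_n/\sqrt{\log n}\to\infty$ and $\psi'\le n^\delta$ on $[-T_n,T_n]$. Let $\tilde\mu$ be the standardized law of $\psi(g)$ with $g$ clipped to this interval.

In both cases $\tilde\mu$ is a $2n^\delta$-Lipschitz image of a Gaussian. Each of its cumulants $\tilde\kappa_k$ differs negligibly from $\kappa_k$.

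**Lemma 5.2.** For fixed $|\boldsymbol\alpha|$, $j$ and $K$, uniformly over levels at most $M$,
$$c_{\boldsymbol\alpha,j}(\gamma,\tilde{\boldsymbol\kappa})=\tilde O(1),\qquad\operatorname{cum}(W_{\boldsymbol\alpha})=\sum_{j<K}u^jc_{\boldsymbol\alpha,j}(\gamma,\tilde{\boldsymbol\kappa})+\tilde O(u^K).$$

*Proof.* Keep $\tilde\mu$ and the polynomials $q_j,\pi_j$ fixed. Form the statistics, with their Gaussian centering, for a matrix with entry law $\tilde\mu$ and other dimensions $(p_1,n_1)$. The fixed polynomials are linear combinations of those adapted to $p_1/n_1$. So by Lemma 5.1 and its counting formula, the joint cumulant equals $R(p_1/n_1,n_1^{-1/2})$ for a polynomial $R$ of degree $O(M)$ in each variable.

Suppose that $M^8\le n_1\le n$ and $|p_1/n_1-\gamma|\le M^{-2}$. Singular values are $1$-Lipschitz in the matrix. Locate their medians by (R) and apply Gaussian concentration. All nonzero eigenvalues then lie within $M^{-2}$ of their Marchenko–Pastur interval, except with probability at most
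$$C\exp(-cn_1M^{-4}n^{-2\delta})\le e^{-M^3}.$$
Expansion into monomials bounds each $L^q$ norm of a statistic by $e^{C_qM\log n}$. So the exceptional event contributes negligibly to every fixed moment.

This has two consequences. First, take $(p_1,n_1)=(p,n)$ and couple $\mu$ and $\tilde\mu$ through $g$. Then $R(\gamma,u)-\operatorname{cum}(W_{\boldsymbol\alpha})$ is negligible.

Second, off the exceptional event each statistic is at most $CM(n_1+\sum_a|x_a|^2)$ in absolute value, since the zero eigenvalues cancel in $Y_j$. Hence
$$R(p_1/n_1,n_1^{-1/2})=\tilde O(1)\qquad\text{for }M^8\le n_1\le M^{16},\quad|p_1/n_1-\gamma|\le M^{-2}.$$

By Markov's inequality, a polynomial $f$ of degree $k$ on an interval of length $l$ satisfies $\sup|f'|\le(2k^2/l)\sup|f|$. In particular, $\sup|f|$ is at most twice the maximum of $|f|$ on any $l/(4k^2)$-net.

Apply this in the first variable, for each $n_1$, to get $R(\gamma,n_1^{-1/2})=\tilde O(1)$. The points $n_1^{-1/2}$ form an $M^{-8}$-net of $[0,M^{-4}]$. So $R(\gamma,\cdot)$ and each of its fixed derivatives are $\tilde O(1)$ on that interval. Taylor's theorem finishes the proof. ∎

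## 6. Proof of Theorem 1

Define differential operators $\mathcal D_j$, and then polynomials $A_j$, by
$$\mathcal D_j=\sum_{\boldsymbol\alpha}\frac{(-1)^{|\boldsymbol\alpha|}}{|\boldsymbol\alpha|!}c_{\boldsymbol\alpha,j}\,\partial_{\boldsymbol\alpha},\qquad\exp\Big(\sum_{j\ge1}u^j\mathcal D_j\Big)\varphi_\kappa=\varphi_\kappa\sum_{j\ge0}u^jA_j(\boldsymbol\kappa)=:\varphi_\kappa A(\boldsymbol\kappa).\tag{6.1}$$
This is an identity of formal power series in $u$. By Lemma 5.1, $A_j$ has degree at most $4j$ in the statistics. By Lemma 5.2, the coefficients of $A_j(\tilde{\boldsymbol\kappa})$ and of $A_j(\mathbf 0)$ are $\tilde O(1)$.

**Proposition 6.1.** For every $K$,
$$\Big\|\operatorname{Law}(\mathbf Y(X))-\varphi_{\tilde\kappa}\sum_{j<K}u^jA_j(\tilde{\boldsymbol\kappa})\Big\|_{TV}=\tilde O(u^K).$$

*Proof.* We may replace $\mathbf Y$ by $W$. Let $Z$ be independent of $W$ with density $\varphi_{\tilde\kappa}$, and translate both so that $\mathbb EZ=0$. Put $J=2K+2$. For $1\le m\le J+1$ let
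$$\mathcal K_m=\frac1{m!}\sum_{|\boldsymbol\alpha|=m}\big(\operatorname{cum}(W_{\boldsymbol\alpha})-\operatorname{cum}(Z_{\boldsymbol\alpha})\big)\partial_{\boldsymbol\alpha}.$$
The coefficients are $\tilde O(u)$ by Lemmas 5.1 and 5.2.

*Smooth test functions.* Let $W_s=sW+\sqrt{1-s^2}\,Z$. Formula (4.2) and Gaussian integration by parts give
$$\frac d{ds}\mathbb E\Psi(W_s)=\sum_mms^{m-1}\mathbb E\,\mathcal K_m\Psi(W_s)+\tilde O(u^{K+1})\|\Psi\|_{C^{J+1}}.$$
Put
$$\mathcal E_s=\sum_{i\le K}\frac1{i!}\Big(\sum_m(1-s^m)\mathcal K_m\Big)^i .$$
In $\frac d{ds}\mathbb E\,\mathcal E_s\Psi(W_s)$ everything cancels, except the remainder above and products of $K+1$ operators $\mathcal K_m$. Integrating over $s\in[0,1]$ gives, with $k=(K+1)(J+1)$,
$$\mathbb E\Psi(W)=\int\Psi\,\mathcal E_0^*\varphi_{\tilde\kappa}+\tilde O(u^{K+1})\|\Psi\|_{C^k}.\tag{6.2}$$

*Bounded test functions.* It suffices to treat smooth compactly supported $\Psi$ with $|\Psi|\le1$. Put $\tau=n^{-1/k}$, $i=kK$ and $\Psi_1=(1-e^{\tau\Delta})^i\Psi$.

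The function $\Psi-\Psi_1$ is a fixed linear combination of the functions $e^{j\tau\Delta}\Psi$ with $j\ge1$. Its $C^k$ norm is therefore $O(\tau^{-k/2})=O(1/u)$, and (6.2) applies to it with error $\tilde O(u^K)$.

On the other hand, $\Psi_1=(-\Delta)^i\Psi_2$, where
$$\Psi_2=\Big(\int_0^\tau e^{t\Delta}dt\Big)^i\Psi,\qquad|\Psi_2|\le\tau^i=n^{-K}.$$
Since also $|\Psi_1|\le2^i$, Lemma 4.3 gives $\mathbb E\Psi_1(W)=\tilde O(n^{-K})$. Ordinary integration by parts gives the same bound for $\int\Psi_1\mathcal E_0^*\varphi_{\tilde\kappa}$.

Thus $\operatorname{Law}(W)$ is within $\tilde O(u^K)$ of $\mathcal E_0^*\varphi_{\tilde\kappa}$. Substitute Lemma 5.2 into $\mathcal E_0^*$ and collect powers of $u$. No term of $\mathcal D_j$ with $j<K$ is missed, because its order is at most $2K$. ∎

Define the polynomials of Theorem 1 by
$$P=\sum_{j\ge0}u^jP_j:=A(\boldsymbol\kappa)/A(\mathbf 0).\tag{6.3}$$
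A priori, $P_j$ could involve every level up to $M$.

**Lemma 6.2.** There is an absolute constant $C_0$ such that, for $j\ge1$ and $M\ge C_0j$, the polynomial $P_j$ does not depend on $M$ and involves only levels at most $C_0j$.

*Proof.* A derivative of $\varphi_\kappa$ of order $m$ equals $\varphi_\kappa$ times a polynomial whose degree in $\kappa$ and $(2+\kappa)^{-1}$ is at most $m$. By Lemma 5.1, it follows that
$$(2+\kappa)^{4j}P_j\ \text{ is a polynomial in }\boldsymbol\kappa\text{ of weight at most }C_0j.\tag{6.4}$$
It therefore suffices to study Taylor coefficients of bounded weight at $\boldsymbol\kappa=\mathbf 0$. For a monomial $\mathfrak m$ in $\boldsymbol\kappa$, write $[\mathfrak m]$ for the corresponding coefficient.

For a polynomial $R$ in the statistics, let $\mathsf E_{\boldsymbol\kappa}R$ be its expectation, viewed as a polynomial in $u$, $\gamma^{\pm1/2}$ and $\boldsymbol\kappa$. As formal series in $u$,
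$$\mathsf E_{\boldsymbol\kappa}R=\int R\,\varphi_\kappa A(\boldsymbol\kappa)=\int R\,\rho P\,\varphi_0A(\mathbf 0),\tag{6.5}$$
because (6.1) was constructed to have the correct cumulants.

For actual dimensions $p,n$, the moment–cumulant formula also gives
$$\mathsf E_{\boldsymbol\kappa}R=\mathbb E\Big[\exp\Big(\sum_{k\ge3}\frac{\kappa_k}{k!}\sum_e\partial_e^k\Big)(R\circ\mathbf Y)(G)\Big],$$
where $e$ runs over the matrix entries.

Let $\mathfrak m$ have weight $w\le2M$. Gaussian integration by parts shows that $[\mathfrak m]\mathsf E_{\boldsymbol\kappa}R=\mathbb E[(R\circ\mathbf Y)(G)H(G)]$, where $H$ is a polynomial of degree at most $w$ that does not depend on $R$. Averaging over the group makes $H$ invariant. By (I), $H$ is then a linear combination of the monomials $R_1,\dots,R_d$ of total level at most $w/2$.

Let $\mathsf G=(\mathsf E_{\mathbf 0}R_iR_l)$ be their Gram matrix. Cramer's rule gives
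$$\det\mathsf G\cdot[\mathfrak m]\mathsf E_{\boldsymbol\kappa}R=\sum_{i,l}\mathsf E_{\mathbf 0}(RR_i)\,(\operatorname{adj}\mathsf G)_{il}\,[\mathfrak m]\mathsf E_{\boldsymbol\kappa}R_l .$$
This holds for all integers $p,n$, and hence identically in $\gamma$ and $u$. At $u=0$, $\mathsf G$ is the Gram matrix of distinct monomials under a standard Gaussian law, so it is invertible.

Consequently there is a formal series $L_{\mathfrak m}$ in $u$, with coefficients in the span of $R_1,\dots,R_d$ and independent of $M$, such that $[\mathfrak m]\mathsf E_{\boldsymbol\kappa}R=\mathsf E_{\mathbf 0}(RL_{\mathfrak m})$ for all $R$. Comparing with (6.5),
$$\int R\,\big([\mathfrak m](\rho P)-L_{\mathfrak m}\big)\,\varphi_0A(\mathbf 0)=0\qquad\text{for all }R.$$
The lowest nonzero $u$-coefficient of the difference would be a polynomial orthogonal to all polynomials under $\varphi_0$. So $[\mathfrak m](\rho P)=L_{\mathfrak m}$.

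The Taylor coefficients of $(2+\kappa)^{4j}\rho^{-1}$ involve only levels $1$ and $2$. Hence the coefficients of weight at most $w$ of $(2+\kappa)^{4j}P_j$ do not depend on $M$ and involve only levels at most $\max(2,w/2)$. Now use (6.4). ∎

**Completion of the proof.** The assertions about the coefficients of $P_j$ and about odd $j$ follow from Lemma 5.1 and (6.3). Fix $K$, $\ell$ and $L$, and let
$$w=\mathbf 1_{\Omega_L}\,\rho\sum_{j<K}u^jP_j .$$
By Lemma 6.2, $|w|\le n^{C_1}$ with $C_1$ independent of $\delta$. Replacing $\boldsymbol\kappa$ by $\tilde{\boldsymbol\kappa}$ changes $w$ negligibly, and we make this replacement.

Choose $K'\ge K+2C_1+1$. Then choose $\delta$ so small that each of the finitely many factors $n^{C\delta}$ below is at most $1/u$.

By Proposition 6.1 for Gaussian entries, the signed measure $w\cdot\operatorname{Law}(\mathbf Y(G))$ is within $O(u^K)$ of
$$\mathbf 1_{\Omega_L}\varphi_{\tilde\kappa}\Big(\sum_{j<K}u^jP_j\Big)\Big(\sum_{j<K'}u^jA_j(\mathbf 0)\Big).$$
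By (6.3), the product of the two sums equals
$$\sum_{j\le K}u^jA_j(\tilde{\boldsymbol\kappa})-u^KP_K+\tilde O(u^{K+1})\qquad\text{in }L^2(\varphi_{\tilde\kappa}).$$
Lemma 6.2 gives $\|P_K\|_{L^2(\varphi_{\tilde\kappa})}=O(1)$. By Cauchy–Schwarz, removing $\mathbf 1_{\Omega_L}$ costs $O(n^{1/2-cL^2})$, which is $O(u^K)$ for large $L$. Proposition 6.1 for $\mu$, at order $K+1$, now yields
$$\|\operatorname{Law}(\mathbf Y(X))-w\cdot\operatorname{Law}(\mathbf Y(G))\|_{TV}=O(u^K).$$

Apply Proposition 3.3, with $D=K$, to functions of $\mathbf Y$. Together with the last display, it gives $\mathbb E|\Pi_n-w|(\mathbf Y(G))=O(u^K)$. Applying it once more, to $\mathbf 1_A$, proves Theorem 1. ∎

## 7. Proof of Theorem 2

By transposition we may assume $p<n$. Let $\mathsf P$ and $\mathsf W$ be the laws of $\lambda=(\lambda_1,\dots,\lambda_p)$ for $X$ and $G$. The density of $\mathsf W$ is proportional to
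$$\prod_{i<j}(\lambda_i-\lambda_j)\prod_i\lambda_i^{(n-p-1)/2}e^{-n\lambda_i/2}.$$
Theorem 1 with $K=\ell=2$ gives
$$\|\mathsf P-\mathbf 1_{\Omega_L}\rho\,\mathsf W\|_{TV}=O(1/n).\tag{7.1}$$
We realize the two factors of $\rho$ as motions of the eigenvalues.

**Step 1: the factor involving $Y_2$.** Put $\beta=\kappa/(2p)$ and
$$\phi(x)=\frac{(1+\beta(1+\gamma))x}{1+\beta x}.$$
Restrict $\mathsf W$ to $\{\lambda_1\le2\lambda_+\}$, and let $\mathsf W'$ be its image when $\phi^{-1}$ is applied to every eigenvalue.

We have $\phi(x)-\phi(y)=(x-y)\sqrt{\phi'(x)\phi'(y)}$. Therefore, on the rigidity event, $d\mathsf W'/d\mathsf W=\exp\sum_iH(\lambda_i)$, where
$$\begin{aligned}H(x)&=\frac n2\log(1+\beta(1+\gamma))-\frac{n+p+1}2\log(1+\beta x)-\frac n2(\phi(x)-x)\\&=\frac\kappa{4\gamma}\big(x^2-2(1+\gamma)x+1+\gamma\big)-\frac{\beta x}2+\frac{n\beta^2}4\big(3(1+\gamma)x^2-2x^3-(1+\gamma)^2\big)+O(n^{-2}).\end{aligned}$$
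By (R), the averages of $\lambda_i$, $\lambda_i^2$ and $\lambda_i^3$ are $1$, $1+\gamma$ and $1+3\gamma+\gamma^2$, up to $\tilde O(1/n)$. Substituting these in the second and third terms gives, on the rigidity event,
$$\frac{d\mathsf W'}{d\mathsf W}=\exp\Big(\frac\kappa2Y_2-\frac{\kappa^2}8+\tilde O(1/n)\Big).\tag{7.2}$$

**Step 2: the factor involving $Y_1$.** Write $\lambda=R\theta$, with $R=p^{-1}\sum_i\lambda_i$. Under $\mathsf W$, $R$ and $\theta$ are independent and $npR$ is $\chi^2_{np}$. Moreover,
$$Y_1=\sqrt{np/2}\,(R-1),\qquad Y_2(\lambda)=R^2Y_2(\theta)+\frac{R^2-1}2+\frac{(1+\gamma)Y_1^2}p .$$
So in (7.1) and (7.2) we may replace $Y_2(\lambda)$ by $Y_2(\theta)$ on $\Omega_L$, at cost $\tilde O(1/n)$. We may also do so in the definition of $\Omega_L$, since the new event lies between $\Omega_{L-1}$ and $\Omega_{L+1}$.

By Stirling's formula, on $[-L\sqrt{\log n},L\sqrt{\log n}]$ the density of $Y_1$ under $\mathsf W$ is the standard normal density times $1+\tilde O(1/n)$. Let $\xi$ be standard normal, and put
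$$R_a=1+\sqrt{\frac{2+a}{np}}\;\xi,\qquad\Theta=\mathbf 1\{|Y_2(\theta)|\le L\sqrt{\log n}\}\,e^{\kappa Y_2(\theta)/2-\kappa^2/8}\operatorname{Law}_{\mathsf W}(\theta).$$

By (7.1), in the coordinates $(R,\theta)$ the law $\mathsf P$ is within $\tilde O(1/n)$ of $\operatorname{Law}(R_\kappa)\otimes\Theta$. In particular $\Theta$ has mass $1+\tilde O(1/n)$.

By (7.2), a restriction of $\mathsf W'$ is equally close to $\operatorname{Law}(R_0)\otimes\Theta$. Since $\mathsf W'$ has mass at most one, the same holds for $\mathsf W'$ itself. Multiplying by independent radial factors, we conclude that
$$\|\operatorname{Law}_{\mathsf P}(R_0\lambda_1)-\operatorname{Law}_{\mathsf W'}(R_\kappa\lambda_1)\|_{TV}=\tilde O(1/n).\tag{7.3}$$

**Step 3: smoothness at the edge scale.** We claim that on every interval of radius $cn^{-2\delta}$, each of $F_n$ and $F_n^G$ is within $O(1/n)$ of a smooth function whose $k$th derivative is $O(n^{2k\delta})$ for every $k$. It suffices to treat $F_n$, since the Gaussian law is admissible.

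Put $\omega=n^{-2/3+\delta}$ and $m=n\omega^{3/2}=n^{3\delta/2}$. Choose a smooth nondecreasing function $b$ that is $0$ below $\lambda_+-2\omega$, is $1$ above $\lambda_+-\omega$, and satisfies $b'\le C/\omega$. For $|t|\le\omega/m^2$ set $\lambda_i^t=\lambda_i+tb(\lambda_i)$. Let
$$\mathcal A=\Omega_L\cap\{\max_i|\lambda_i-\bar\lambda_i|\le\omega/2\}.$$

On $\mathcal A$ only $O(m)$ eigenvalues move, and $\lambda_1^t=\lambda_1+t$. The image of $\mathcal A$ is contained in $\Omega_{L+1}$ and contains $\Omega_{L-1}\cap\{\max_i|\lambda_i-\bar\lambda_i|\le\omega/4\}$. By (7.1), (R) and a change of variables,
$$\mathsf P(\lambda_1\le x+t)=\int_{\mathcal A\cap\{\lambda_1\le x\}}e^{\mathcal H(t)}\rho\,d\mathsf W+O(1/n).\tag{7.4}$$
Here, with $b_i=b(\lambda_i)$ and $b_{ij}=(b_i-b_j)/(\lambda_i-\lambda_j)$,
$$\begin{aligned}\mathcal H(t)={}&\sum_{i<j}\log(1+tb_{ij})+\log\frac{\rho(\lambda^t)}{\rho(\lambda)}\\&+\sum_i\Big[\log(1+tb'(\lambda_i))+\frac{n-p-1}2\log\Big(1+\frac{tb_i}{\lambda_i}\Big)-\frac{ntb_i}2\Big].\end{aligned}$$

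Since $\lambda_+-\bar\lambda_j\asymp(j/n)^{2/3}$, on $\mathcal A$ we have $|b_{ij}|\le C/\omega$ and $\sum b_{ij}^2\le Cm^2/\omega^2$. Hence $\mathcal H^{(k)}(t)=O(m^2\omega^{-k})$ for $k\ge2$.

The first derivative needs a cancellation. Fix a large constant $C'$. In $\mathcal H'(0)$, the pairs $i,j\le C'm$, the terms $b'(\lambda_i)$ and the term involving $\rho$ contribute $O(m^2/\omega)$. What remains is
$$\sum_ib_i\Big[\sum_{j>C'm}\frac1{\lambda_i-\lambda_j}+\frac{n-p-1}{2\lambda_i}-\frac n2\Big].$$
When $b_i\neq0$, the inner sum equals
$$n\int_{\lambda_-}^{\lambda_+}\frac{d\nu_\gamma(y)}{\lambda_+-y}+O(n\sqrt\omega)=\frac n2-\frac{n-p}{2\lambda_+}+O(m/\omega).$$
So $\mathcal H'(0)=O(m^2/\omega)$. Since $\mathcal H(0)=0$, we obtain $|\partial_t^ke^{\mathcal H(t)}|\le C_k(m^2/\omega)^k$ for $|t|\le\omega/m^2=n^{-2/3-2\delta}$. The claim follows from (7.4).

**Step 4: Taylor expansion.** For $s>n^\delta$ the theorem follows from (R) and the rapid decay of $F'$ and $F''$. So assume $s_0\le s\le n^\delta$, and let $f$ and $f_G$ be the smooth approximations of $F_n$ and $F_n^G$ around $s$.

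Put $x=(m_n+\sigma_ns)/n$. Then
$$x=\lambda_++\tilde O(n^{-2/3}),\qquad\phi(x)=x-\frac{\kappa\lambda_+}{\sqrt{np}}+\tilde O(n^{-5/3}),\qquad\frac{n\lambda_+}{\sigma_n\sqrt{np}}=h\,(1+O(1/n)).$$
Evaluate (7.3) on $(-\infty,x]$ and discard the negligible event $|\xi|>\log n$. With both expectations restricted to $|\xi|\le\log n$, we get
$$\mathbb Ef(s-\sqrt2\,h\xi)=\mathbb Ef_G(s-\kappa h-\sqrt{2+\kappa}\,h\xi)+\tilde O(1/n).$$
Since $h^3=O(1/n)$, Taylor's theorem gives
$$f(s)+h^2f''(s)=f_G(s-\kappa h)+(1+\kappa/2)h^2f_G''(s-\kappa h)+\tilde O(1/n).\tag{7.5}$$
This holds throughout an interval of radius of order $n^{-2\delta}$.

We use the standard interpolation inequality. If $|D|\le\eta\le1$ and $|D^{(k)}|\le Cl^{-k}$ on an interval of length $l$, then $|D^{(j)}|\le C'l^{-j}\eta^{1-j/k}$ for $j<k$. Take $k\ge1/\delta$ and apply it twice.

- By (7.5), $f-f_G(\cdot-\kappa h)=\tilde O(n^{-2/3})$. So the second derivative of this difference is also $\tilde O(n^{-2/3})$.
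- By (G), $f_G-F=O(n^{-2/3})$. So the first two derivatives of this difference are $\tilde O(n^{-2/3})$.

Substituting in (7.5),
$$\begin{aligned}f(s)&=f_G(s-\kappa h)+\frac\kappa2h^2f_G''(s-\kappa h)+\tilde O(1/n)\\&=f_G(s)-\kappa hF'(s)+\frac{\kappa^2+\kappa}2h^2F''(s)+\tilde O(1/n).\end{aligned}$$
Since $\delta$ is arbitrarily small, this is the stated expansion. The two consequences follow from (G) and $h\asymp n^{-1/3}$. ∎
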